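\documentclass[10pt,a4paper,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Var}{\operatorname{Var}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Ergodicity of every step cocycle over typical IETs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be any nonzero step function on $[0,1)$ with zero mean, and let $G_f$ be the closed subgroup of $\R$ generated by its values. We prove that the skew product
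\[(x,t)\mapsto (T(x),t+f(x))\]
is ergodic on $[0,1)\times G_f$ for almost every irreducible interval exchange transformation $T$. Argentieri, Berk and Trujillo obtained this for almost every $f$ with at least two discontinuities. The case $f=\chi_{[0,1/2)}-\chi_{[1/2,1)}$ answers a question of Chaika and Robertson. We also prove that over an arbitrary ergodic base, given a power saving for the Birkhoff sums, one discontinuity in generic position is enough for ergodicity.
\end{abstract}
\maketitle

\section{Introduction}

Many flows on non-compact surfaces, and many extensions of area-preserving flows on compact ones, have a Poincar\'e map which is a \emph{skew product} over an \emph{interval exchange transformation} (IET). Such maps preserve an infinite measure, and deciding whether they are ergodic is a basic problem. This article treats the case where the cocycle is a step function.

Let $I=[0,1)$, with Lebesgue measure $|\cdot|$. A nonzero, right-continuous step function with zero mean can be written uniquely as
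\begin{equation}\label{eq:step}
f=\sum_{i=1}^m\sigma_i\big(\beta_i-\chi_{[0,\beta_i)}\big),\qquad m\geq1,
\end{equation}
with \emph{discontinuities} $0<\beta_1<\dots<\beta_m<1$ and \emph{jumps} $\sigma_i\neq0$. Let $G_f$ be the closed subgroup of $\R$ generated by the values of $f$. For a measure-preserving automorphism $T$ of $I$, we put
\[T_f(x,t)=(T(x),t+f(x)),\qquad S_nf=\sum_{j=0}^{n-1}f\circ T^j.\]
The map $T_f$ acts on $I\times G_f$ and preserves the product of the Lebesgue and Haar measures. Ergodicity always refers to this measure, or to the Lebesgue measure when the space is $I\times\R$.

\subsection{Statement of the main results}
For an irreducible permutation $\pi$ of $d\geq2$ symbols, the IETs of $I$ with permutation $\pi$ are parametrized by their length vectors, which fill a simplex. `Almost every IET' refers to the Lebesgue measure on these simplices. Our main result puts no condition on the step function.

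\begin{theorem}\label{thm:main}
Let $f$ be a nonzero step function on $I$ with zero mean. For almost every irreducible IET $T$ of $d\geq 2$ intervals, the skew product $T_f$ is ergodic on $I\times G_f$.
\end{theorem}

\begin{remark}
The exceptional set has to depend on $f$. Indeed, if $T$ is an ergodic IET and $u$ is a non-constant step function, then $f=u-u\circ T$ is a nonzero step function and $T_f$ is not ergodic.
\end{remark}

Over rotations, step cocycles have a long history. For instance, Oren \cite{Oren} determined when $\chi_{[0,\beta)}-\beta$ is ergodic. For more intervals, Conze and Fr\k{a}czek \cite{CF} found ergodic examples over IETs of periodic type, and Fr\k{a}czek and Ulcigrai \cite{FU} found non-ergodic families. Chaika and Robertson \cite{CR} proved ergodicity for linearly recurrent IETs and almost every step function. Argentieri, Berk and Trujillo \cite{ABT} proved it for almost every IET and almost every step function with $m\geq2$. Both proofs perturb the cocycle, so they give no information about a prescribed $f$.

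Chaika and Robertson asked whether $\chi_{[0,1/2)}-\chi_{[1/2,1)}$ gives an ergodic $\Z$-extension of almost every IET \cite[Question 1.4]{CR}. Berk and Trujillo \cite{BT} proved this for symmetric permutations, by an argument that relies on the symmetry, and left the general case open. Theorem \ref{thm:main} answers the question for all irreducible permutations.

Our second result fixes the base instead of the cocycle. The base need not be an IET, and only one discontinuity has to be generic.

\begin{theorem}\label{thm:base}
Let $T$ be an ergodic measure-preserving automorphism of $I$, let $g:I\to\R$ be bounded and measurable, and let $\sigma\neq0$. Put $f_\beta=g+\sigma(\beta-\chi_{[0,\beta)})$. For almost every $\beta\in(0,1)$ such that
\begin{equation}\label{eq:saving}
\liminf_{n\to\infty}\frac{\log(1+\|S_nf_\beta\|_{L^1})}{\log n}<1,
\end{equation}
the skew product $T_{f_\beta}$ is ergodic on $I\times\R$.
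\end{theorem}

The following consequence contains the main theorem of \cite{ABT}. It also allows $m=1$ and arbitrary jumps.

\begin{corollary}
Almost every irreducible IET $T$ has the following property. For every $m\geq1$, all nonzero $\sigma_1,\dots,\sigma_m$ and almost every $(\beta_1,\dots,\beta_m)$, the function \eqref{eq:step} defines an ergodic skew product on $I\times\R$.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:dev} below, for almost every $T$ all mean-zero step functions satisfy \eqref{eq:saving}. Apply Theorem \ref{thm:base} to $\beta_1$, with the other parameters fixed, and use Fubini's theorem. The set of non-ergodic parameters is measurable by Lemma \ref{lem:selection}.
\end{proof}

\begin{remark}
We do not know whether \eqref{eq:saving} can be dropped for mean-zero step functions over ergodic IETs. The problem of treating \emph{every} uniquely ergodic IET and almost every step function (compare \cite[Question 1.3]{CR}) thus remains open for IETs that equidistribute extremely slowly.
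\end{remark}

From \cite{CR} and \cite{ABT} we take the overall plan: find a return with bounded Birkhoff sum at a well-behaved scale, and then perturb a parameter. The idea of forcing such returns through a power bound on the Birkhoff sums also comes from these papers; see in particular \cite[Section 4]{ABT}. We use it in the following general form, in which the scales to be avoided may depend on the point.

\begin{theorem}\label{thm:returns}
For every $0<\theta<1$ there exists $0<\eta<1$ with the following property. Let $T$ be a measure-preserving automorphism of $I$, let $f:I\to\R$ be measurable, let $K\subseteq I$ have positive measure, and let $B_0,B_1,\ldots\subseteq K$ be measurable. Suppose that, along one sequence of integers $k\to\infty$,
\begin{enumerate}[\rm(i)]
\item $\big|\{x:\max_{n<2^k}|S_nf(x)|>2^{\theta k}\}\big|\to0$,
\item $\frac1k\sum_{l<k}|B_l|\leq\eta|K|$.
\end{enumerate}
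Then for every $\epsilon>0$ there exist $l\geq0$, $n\in[2^l,2^{l+1})$ and $x\in I$ such that
\[x,\,T^n(x)\in K\setminus B_l,\qquad |S_nf(x)|<\epsilon.\]
\end{theorem}

\subsection{Scheme of the proof of Theorem \ref{thm:main}}
The main task is to find one nonzero essential value. If there is none for a positive measure set of length vectors $\lambda$, we obtain a set $K$ of pairs $(\lambda,x)$ to which no orbit returns with Birkhoff sum in a given window $U$. Theorem \ref{thm:returns} provides a return to $K$ with small Birkhoff sum, at a scale where the Rauzy--Veech towers are balanced.

Since the discontinuities of $f$ cannot be moved, we \emph{move the towers}. The position of a floor is a linear function of the lengths of the induced IET, and its gradient is a discrepancy vector. If the discrepancy vectors at the points $\beta_i$ stay bounded, a classical argument gives a nonzero essential value. If they are large, a change of $\lambda$ too small to affect the combinatorics of the return slides the orbit across some $\beta_i$. This changes the Birkhoff sum by a bounded amount, and the jump $\sigma_i$ brings it into $U$. The perturbation distorts the measure by a bounded factor, so both ends of the orbit can be kept in $K$, which is a contradiction.

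\subsection{Outline of the article}
Section \ref{sc:notations} fixes the notation and states three propositions on typical IETs. Theorems \ref{thm:main} and \ref{thm:base} are proved in Sections \ref{sc:main} and \ref{sc:base}. Section \ref{sc:aux} contains the proofs of Theorem \ref{thm:returns} and of the three propositions. A measurable selection lemma is proved in Appendix \ref{appendix}.

\section{Notations}\label{sc:notations}

\subsection{Interval exchange transformations}
Let $\A$ be an alphabet of $d\geq2$ symbols. We fix an irreducible permutation $\pi=(\pi_0,\pi_1)$, where the bijections $\pi_0,\pi_1:\A\to\{1,\dots,d\}$ give the order of the intervals before and after the exchange. Let $\Lambda$ be the open simplex of positive vectors $\lambda\in\R^\A$ with $|\lambda|_1=1$, and let $\mu$ be the normalized Lebesgue measure on $\Lambda$. We write $T_\lambda$, or just $T$, for the IET of $I$ with data $(\pi,\lambda)$. It is ergodic for almost every $\lambda$ \cite{Masur82,Veech82}.

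\subsection{Rauzy--Veech induction}
We refer to \cite{Viana} for this material. For almost every $\lambda$ the induction can be iterated indefinitely. Its first $r$ steps follow a path $\gamma$ in the Rauzy graph, which determines an invertible non-negative integer matrix $A_\gamma$. The induced map is an IET whose permutation depends only on $\gamma$ and whose length vector $y$ satisfies $\lambda=A_\gamma y$. The return time $q_\alpha$ of its interval labelled $\alpha$ is the sum of the $\alpha$-th column of $A_\gamma$. The length vectors that follow $\gamma$ form the set
\[\Delta_\gamma=\{A_\gamma y: y_\alpha>0\text{ for all }\alpha,\ \langle q,y\rangle=1\}.\]
For $\lambda\in\Delta_\gamma$, the interval $I$ splits into $d$ Rokhlin towers. The tower $\alpha$ has $q_\alpha$ \emph{floors}, which are intervals of length $y_\alpha$. We label a floor by its tower and its level, so that it makes sense to speak of the same floor for different $\lambda\in\Delta_\gamma$. We need three facts.

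\begin{enumerate}[(T1)]
\item The left-to-right order of the floors is the same throughout $\Delta_\gamma$, because they are disjoint and vary continuously on this convex set. So the left endpoint of a floor $F$ is
\[e_F(y)=\langle\nu(F),y\rangle,\]
where $\nu_\alpha(F)$ is the number of floors of the tower $\alpha$ to the left of $F$.
\item Call $u=x-e_F(y)$ the \emph{offset} of a point $x\in F$. Below the top of a tower, $T$ moves a point one level up and keeps its offset. A point with offset $u$ in the top floor of the tower $\alpha$ is sent to $e_{F'}(y)+u+L(y)$. Here $F'$ is the base of any tower $\alpha'$, and $L$ is a linear form with coefficients in $\{-1,0,1\}$ that depends only on $\gamma,\alpha,\alpha'$.
\item At each step of the induction the partition into floors is refined, no $q_\alpha$ decreases, no $y_\alpha$ increases, and $\max_\alpha q_\alpha$ at most doubles.
\end{enumerate}

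\subsection{Balanced and separated scales}
From now on, $N$ stands for $2^l$ whenever a \emph{scale} $l\geq0$ is under discussion.

\begin{definition}
Let $R\geq2$ and $N>R$. The \emph{towers of scale $l$} are those obtained at the first time of the induction at which $\max_\alpha q_\alpha\geq N/R$. The scale $l$ is \emph{$R$-balanced} for $\lambda$ if these towers satisfy:
\begin{enumerate}[(B1)]
\item $q_\alpha\geq N/R^2$ and $y_\alpha\geq1/N$ for all $\alpha$;
\item every orbit segment of length $N$ visits every floor.
\end{enumerate}
Scales with $N\leq R$ are not balanced.
\end{definition}

For fixed $l$ and $R$, the paths $\gamma$ stopped in this way have disjoint sets $\Delta_\gamma$. At a balanced scale, (T3) and $\langle q,y\rangle=1$ give
\begin{equation}\label{eq:sizes}
N/R^2\leq q_\alpha\leq N,\qquad 1/N\leq y_\alpha\leq R^2/N.
\end{equation}

\begin{proposition}\label{prop:bal}
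For every $\epsilon>0$ there exists $R\geq2$ such that, for almost every $\lambda$, the set of scales that are not $R$-balanced has upper density at most $\epsilon$.
\end{proposition}

Bounds like the next one go back to Zorich \cite{Zorich97}; see also \cite{MMY}. We include a short proof.

\begin{proposition}\label{prop:dev}
There exists $0<\theta<1$, depending only on $\pi$, such that for almost every $\lambda$, every mean-zero function $f$ of bounded variation satisfies $\sup|S_nf|=o(n^\theta)$.
\end{proposition}

\begin{definition}
Fix $f$ as in \eqref{eq:step}. We say that $\lambda$ is \emph{$(N,\rho)$-separated} if, for every $i$, the interval $J_i=[\beta_i-\rho/N,\beta_i+\rho/N]$ lies in $(0,1)$, contains no discontinuity of $f$ other than $\beta_i$, and has the following property. For $0<|j|\leq2N$, the map $T_\lambda^j$ is a translation on $J_i$, and $T_\lambda^j(J_i)$ contains no discontinuity of $f$.
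\end{definition}

\begin{proposition}\label{prop:sep}
For every $f$ as in \eqref{eq:step}, the quantity
\[\varepsilon(\rho):=\sup_{N\geq1}\mu\{\lambda:\lambda\text{ is not }(N,\rho)\text{-separated}\}\]
tends to $0$ as $\rho\to0$.
\end{proposition}

\subsection{Essential values}
Let $T$ be ergodic and let $f$ take values in a closed subgroup $G$ of $\R$. A number $a$ is an \emph{essential value} of $f$ if, for every $\epsilon>0$ and every $Y\subseteq I$ of positive measure, there exists $n\in\Z$ such that $Y\cap T^{-n}Y\cap\{|S_nf-a|<\epsilon\}$ has positive measure. (As usual, $S_{-n}f=-S_nf\circ T^{-n}$.) Let $E(f)$ be the set of essential values.

For $0<a<b$ put $U(a,b)=\{t:a\leq|t|\leq b\}$. We say that $Y$ \emph{avoids} a set $U$ if $|Y|>0$ and $Y\cap T^{-n}Y\cap\{S_nf\in U\}$ is null for all $n\geq1$. The following facts are due to Schmidt \cite[Chapters 3 and 5]{Schmidt}.

\begin{enumerate}[(E1)]
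\item $E(f)$ is a closed subgroup of $G$. Every $T_f$-invariant function on $I\times G$ is invariant under translation of the fibre by elements of $E(f)$. The map $T_f$ is ergodic on $I\times G$ if and only if $E(f)=G$.
\item If $U(a,b)\cap E(f)=\emptyset$, then some set avoids $U(a,b)$. Conversely, if some set avoids $U(a,b)$, then no essential value $t$ satisfies $a<|t|<b$.
\end{enumerate}

\begin{lemma}\label{lem:selection}
Let $Z$ be an open subset of a Euclidean space. Let $T_z$ and $f_z$, $z\in Z$, be measure-preserving automorphisms of $I$ and real functions on $I$, jointly Borel in $(z,x)$. Let $U=U(a,b)$. Then the set $Z_U$ of parameters for which some set avoids $U$ is Lebesgue measurable. Moreover, there is a Borel set $K\subseteq Z\times I$ whose fibres $K_z$ satisfy $|K_z|>0$ for almost every $z\in Z_U$, and
\begin{equation}\label{eq:avoid}
x,\,T_z^n(x)\in K_z\ \Longrightarrow\ S_nf_z(x)\notin U\qquad\text{for all }z\in Z,\ x\in I,\ n\geq1.
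\end{equation}
\end{lemma}

By (E2), among the parameters with $T_z$ ergodic, $E(f_z)=\{0\}$ holds exactly on $\bigcap_{p\geq2} Z_{U(1/p,p)}$. Likewise, $E(f_z)\neq\R$ holds exactly on the union of the sets $Z_{U(a,3a)}$ over rational $a>0$. Both conditions are therefore measurable in $z$.

\section{Proof of Theorem \ref{thm:main}}\label{sc:main}

Fix $f$ as in \eqref{eq:step}, and put $V=\sum_i|\sigma_i|$ and $\sigma_*=\min_i|\sigma_i|$. Steps 1--6 show that $E(f)\neq\{0\}$ for almost every $\lambda$. Step 7 deduces ergodicity.

\subsection*{Step 1 - Choose the constants and the set $K$}
Take $\theta$ from Proposition \ref{prop:dev}, then $\eta$ from Theorem \ref{thm:returns}, and then $R$ from Proposition \ref{prop:bal} with $\epsilon=\eta/8$. Put
\[U=U\big(\sigma_*/2,\ 1+30R^4V\big).\]
Suppose that $E(f)=\{0\}$ for a positive measure set of $\lambda$. Lemma \ref{lem:selection} gives a Borel set $K\subseteq\Lambda\times I$ satisfying \eqref{eq:avoid}. We can then choose $\delta>0$ and a Borel set $W\subseteq\Lambda$ with $\mu(W)>0$ such that, for all $\lambda\in W$, the map $T_\lambda$ is ergodic, $E(f)=\{0\}$, $|K_\lambda|\geq\delta$, and the conclusions of Propositions \ref{prop:bal} and \ref{prop:dev} hold. Put
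\[c=\frac{\eta\delta}{200dR^2},\qquad M=(17R^2)^m.\]
By Proposition \ref{prop:sep}, we can fix $0<\rho\leq c/2$ such that
\begin{equation}\label{eq:rho}
\varepsilon(\rho)\big(1+16R^2M/c\big)\leq\tfrac{\eta}{8}\,\mu(W).
\end{equation}
Below, `balanced' means $R$-balanced, and `separated' at scale $l$ means $(2^l,\rho)$-separated.

\subsection*{Step 2 - Show that the discrepancies are large}
Given $\lambda\in W$ and a balanced scale $l$, let $F_i$ be the floor containing $\beta_i$, and put
\[D=\max_{i,\alpha}\big|\nu_\alpha(F_i)-\beta_iq_\alpha\big|.\]
The next claim is a version of the usual Denjoy--Koksma argument for essential values; compare \cite{Oren,CF}.

\begin{claim}\label{cl:large}
For each $\lambda\in W$ and each $D_0>0$, only finitely many scales are balanced, separated, and satisfy $D\leq D_0$.
\end{claim}

\begin{proof}
Suppose there are infinitely many. Since $E(f)=\{0\}$, some set $Y$ avoids $U'=U(\sigma_*/2,\,2R^2(D_0+2)V)$. Let $x_0$ be a density point of $Y$. Take one of these scales, and let $F$ be the floor containing $x_0$. By (B2) there are $1\leq a,b\leq N$ with $T^{-a}(\beta_1),T^b(\beta_1)\in F$.

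Consider the points $T^j(\beta_1)$, $-a\leq j<b$. This segment starts in $F$ and is about to return to $F$, so it visits all the floors of the tower $\alpha$ the same number $n_\alpha$ of times. We have $\sum_\alpha n_\alpha q_\alpha=a+b\leq2N$, hence $\sum_\alpha n_\alpha\leq2R^2$. The number of its points to the left of $\beta_i$ differs from $\sum_\alpha n_\alpha\nu_\alpha(F_i)$ by at most the number of visits to $F_i$, which is at most $2R^2$. By \eqref{eq:step},
\[\big|S_{a+b}f(T^{-a}(\beta_1))\big|\leq2R^2(D_0+1)V.\]
By separation, $S_{a+b}f\circ T^{-a}$ is constant on each of the two halves of $J_1$, and the two values differ by $\sigma_1$. So on one half $J'$ its value lies in $U'$.

The intervals $T^{-a}(J')$ and $T^b(J')$ have length $\rho/N$ and lie within distance $(R^2+1)/N$ of $x_0$. If the scale is large, $Y$ fills more than half of each. Then $Y$ does not avoid $U'$, a contradiction.
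\end{proof}

\subsection*{Step 3 - Construct the perturbations}
Let $l$ be balanced for $\lambda\in W$, with path $\gamma$, and assume $D>R^2$. Consider the vectors $w\in\R^\A$ such that
\begin{equation}\label{eq:w}
\langle q,w\rangle=0,\qquad \max_i\langle\nu(F_i),w\rangle=\max_i|\langle\nu(F_i),w\rangle|=3R^2/N.
\end{equation}
To find one, let $(i,\alpha)$ realize the maximum defining $D$, and put $w_0=\mathbf e_\alpha-q_\alpha y$, where $\mathbf e_\alpha$ is the basis vector. Then $\langle q,w_0\rangle=0$. By \eqref{eq:sizes}, $|w_0|_1\leq1+dR^2$ and
\[|\langle\nu(F_i),w_0\rangle|=\big|\nu_\alpha(F_i)-\beta_iq_\alpha+q_\alpha(\beta_i-e_{F_i}(y))\big|\geq D-R^2.\]
So a multiple of $w_0$ satisfies \eqref{eq:w}.

For each $l$, the conditions \eqref{eq:w} involve only the combinatorial data $(\gamma,F_1,\dots,F_m)$. For each value of these data we fix a solution $w$ of least $\ell^1$-norm. It satisfies
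\begin{equation}\label{eq:wsmall}
N|w|_1\leq\frac{3R^2(1+dR^2)}{D-R^2}.
\end{equation}
Let $W_l$ be the set of $\lambda\in W$ for which $l$ is balanced and separated, $D>R^2$, and
\begin{equation}\label{eq:adm}
|w|_1\leq\frac{c}{4R^2N}.
\end{equation}
By Claim \ref{cl:large} and \eqref{eq:wsmall}, each $\lambda\in W$ belongs to $W_l$ for all but finitely many of its balanced and separated scales, and $N|w|_1\to0$ along these scales.

For $\lambda\in W_l$ and $s\in[0,1]$, define
\[\lambda_s=A_\gamma(y+sw)\in\Delta_\gamma.\]
By \eqref{eq:sizes}, \eqref{eq:w} and \eqref{eq:adm},
\begin{equation}\label{eq:near}
y_\alpha+sw_\alpha\geq\frac1{2N},\qquad |e_{F_i}(y+sw)-\beta_i|\leq\frac{4R^2}{N}.
\end{equation}
For fixed $s$, the map $\lambda\mapsto\lambda_s$ is a piecewise translation on $W_l$. It is at most $M$-to-one: $\lambda_s$ determines $\gamma$, and \eqref{eq:near} leaves at most $16R^2+1$ possibilities for each $F_i$.

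We now perturb the point as well. Call $x$ \emph{interior} if its distance to both endpoints of its floor is at least $3c/N$. Let $\Omega_l$ be the set of pairs $(\lambda,x)$ with $\lambda\in W_l$ and $x$ interior. For such a pair, with $x$ in the floor $F$ at offset $u$, put
\[\Psi_{s,v}(\lambda,x)=\big(\lambda_s,\ e_F(y+sw)+u+v/N\big),\qquad (s,v)\in Q:=[0,1]\times[-2c,2c].\]
The new point lies in the floor $F$ of $\lambda_s$. Hence $\Psi_{s,v}$ is also a piecewise translation which is at most $M$-to-one. It moves $\lambda$ by at most $N|w|_1$, and $x$ by at most $N|w|_1+2c/N$.

\begin{claim}\label{cl:stable}
As $l\to\infty$,
\[\int_Q\int_{\Omega_l}|\chi_K\circ\Psi_{s,v}-\chi_K|\,d\mu\,dx\,ds\,dv\longrightarrow0.\]
\end{claim}

\begin{proof}
Let $\phi$ be continuous on $\overline\Lambda\times[0,1]$. The inner integral is at most
\[(M+1)\|\chi_K-\phi\|_{L^1}+\int_{\Omega_l}|\phi\circ\Psi_{s,v}-\phi|\,d\mu\,dx.\]
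For each $\lambda$, the displacement tends to $0$ along the scales with $\lambda\in W_l$, uniformly in $x,s,v$. By dominated convergence the last term tends to $0$, uniformly on $Q$. The first term can be made arbitrarily small.
\end{proof}

\subsection*{Step 4 - Find a good return}
Put $\kappa=c\rho/(48R^2)$. For $\lambda\in W$, let $B_l(\lambda)$ be the set of $x\in K_\lambda$ for which at least one of the following conditions \emph{fails}.
\begin{enumerate}[(a)]
\item $\lambda\in W_l$.
\item The set of $s\in[0,1]$ for which $\lambda_s$ is not separated has measure at most $c/(16R^2)$.
\item $T^j(x)$ is interior for all $0\leq j\leq2N$.
\item The set of $(s,v)\in Q$ with $\Psi_{s,v}(\lambda,x)\notin K$ has measure at most $\kappa$.
\end{enumerate}
Conditions (b) and (c) are considered only when (a) holds, and (d) only when (a) and (c) hold. We bound the contribution of each condition to
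\[\mathcal B:=\limsup_{k\to\infty}\ \frac1k\sum_{l<k}\int_W\frac{|B_l(\lambda)|}{|K_\lambda|}\,d\mu(\lambda).\]

For (a), the unbalanced scales contribute at most $\frac\eta8\mu(W)$, and the non-separated ones at most $\varepsilon(\rho)$. The remaining failures contribute nothing, since each $\lambda$ has only finitely many of them.

For (b), each fixed $s$ gives a set of $\lambda\in W_l$ of measure at most $M\varepsilon(\rho)$ for which $\lambda_s$ is not separated. By Markov's inequality, (b) contributes at most $16R^2M\varepsilon(\rho)/c$.

For (c), the non-interior points have measure at most $6dc$. Put $p=\min_\alpha q_\alpha\geq N/R^2$. The offset is constant during a passage through a tower, and a passage lasts at least $p$ steps. So if (c) fails, then $T^j(x)$ is non-interior for some multiple $j$ of $p$ with $0\leq j<2N+p$. There are at most $2R^2+2$ such multiples. Thus (c) fails on a set of measure at most $24dR^2c\leq\eta\delta/8$, and it contributes at most $\frac\eta8\mu(W)$.

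Finally, (d) contributes nothing, by Claim \ref{cl:stable} and Markov's inequality.

Together with \eqref{eq:rho}, these bounds give $\mathcal B\leq\frac38\eta\,\mu(W)$. By Fatou's lemma there exists $\lambda\in W$, fixed from now on, such that
\[\liminf_{k\to\infty}\frac1k\sum_{l<k}|B_l(\lambda)|<\eta|K_\lambda|.\]
Hypothesis (i) of Theorem \ref{thm:returns} holds along all $k$, by Proposition \ref{prop:dev}. We obtain $l$, $n\in[N,2N)$ and $x$ such that
\begin{equation}\label{eq:return}
x,\,T^n(x)\in K_\lambda\setminus B_l(\lambda),\qquad|S_nf(x)|<1.
\end{equation}

\subsection*{Step 5 - Follow the perturbed orbit}
For $0\leq j\leq n$, let $F(j)$ and $u_j$ be the floor and the offset of $T^j(x)$. For $s\in[0,1]$ and $|v|\leq c$, write $\Psi_{s,v}(\lambda,x)=(\lambda_s,x_{s,v})$. We claim that $T_{\lambda_s}^j(x_{s,v})$ lies in the floor $F(j)$ of $\lambda_s$, with offset
\begin{equation}\label{eq:offset}
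u_j+v/N+s\Theta_j,\qquad 0\leq j\leq n,
\end{equation}
where $\Theta_j$ does not depend on $(s,v)$ and $|\Theta_j|+|w|_1\leq c/N$.

Indeed, put $\Theta_0=0$. Put $\Theta_{j+1}=\Theta_j$ if $F(j)$ is not a top floor. Otherwise put $\Theta_{j+1}=\Theta_j+L(w)$, where $L$ is the form in (T2) for the passage from $F(j)$ to $F(j+1)$. At most $2R^2+1\leq3R^2$ top floors are met, so $|\Theta_j|\leq3R^2|w|_1$, and the stated bound follows from \eqref{eq:adm}. Since $T^j(x)$ is interior, the number \eqref{eq:offset} lies strictly between $0$ and the length of the floor $F(j)$ of $\lambda_s$. The claim now follows from (T2) by induction on $j$. In particular,
\begin{equation}\label{eq:end}
\big(\lambda_s,T_{\lambda_s}^n(x_{s,v})\big)=\Psi_{s,\,v+sN\Theta_n}\big(\lambda,T^n(x)\big),\qquad|v+sN\Theta_n|\leq2c.
\end{equation}

Let $S(s,v)$ be the $n$-th Birkhoff sum of $f$ at $x_{s,v}$ for the map $T_{\lambda_s}$. Let $F_i'$ be the floor of $\lambda_s$ containing $\beta_i$. By \eqref{eq:near}, there are at most $8R^2+2$ floors from $F_i$ to $F_i'$ inclusive. Each is visited at most $2R^2+1$ times. The original and the perturbed orbit visit the same floors, so their numbers of points in $[0,\beta_i)$ differ by at most $(8R^2+2)(2R^2+1)\leq30R^4$. By \eqref{eq:step} and \eqref{eq:return},
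\begin{equation}\label{eq:bounded}
|S(s,v)|\leq1+30R^4V\qquad\text{for }s\in[0,1],\ |v|\leq c.
\end{equation}

\subsection*{Step 6 - Cross a discontinuity}
Choose $i$ with $\langle\nu(F_i),w\rangle=3R^2/N$. As $\nu(F_i)\neq0$, there is a floor immediately to the left of $F_i$. By (B2) it equals $F(j)$ for some $j<N\leq n$. Put
\[z(s)=T_{\lambda_s}^j(x_{s,0})=e_{F(j)}(y+sw)+u_j+s\Theta_j.\]
This function is affine in $s$. Its slope differs from $3R^2/N$ by at most $|w|_1+|\Theta_j|\leq c/N$, so it lies in $(2R^2/N,4R^2/N)$. Also $-2R^2/N\leq z(0)-\beta_i<0$, by \eqref{eq:sizes}. Hence $z$ takes the value $\beta_i$ in $(0,1)$, and
\begin{equation}\label{eq:close}
|z(s)-\beta_i|\leq\frac{c}{2N}
\end{equation}
on a subinterval of $[0,1]$ of length at least $c/(8R^2)$. By (b), the set of $s$ for which \eqref{eq:close} holds and $\lambda_s$ is separated has measure at least $c/(16R^2)$.

Fix such an $s$ and put $v_0=N(\beta_i-z(s))$. If $|v-v_0|\leq\rho$, then $|v|\leq c$ and
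\[T_{\lambda_s}^j(x_{s,v})=\beta_i+(v-v_0)/N\in J_i.\]
Since $\lambda_s$ is separated and $n<2N$, the function $S(s,\cdot)$ is constant on $[v_0-\rho,v_0)$ and on $[v_0,v_0+\rho]$, and its two values differ by $\sigma_i$. One of them has absolute value at least $\sigma_*/2$, and so lies in $U$ by \eqref{eq:bounded}. Therefore the set
\[P=\{(s,v)\in[0,1]\times[-c,c]:S(s,v)\in U\}\]
has measure at least $c\rho/(16R^2)=3\kappa$.

The shear $(s,v)\mapsto(s,v+sN\Theta_n)$ preserves area. By \eqref{eq:end} and condition (d), applied to both $x$ and $T^n(x)$, the points $x_{s,v}$ and $T_{\lambda_s}^n(x_{s,v})$ belong to $K_{\lambda_s}$ for all $(s,v)\in P$ outside a set of measure at most $2\kappa$. This contradicts \eqref{eq:avoid}. Thus $E(f)\neq\{0\}$ for almost every $\lambda$.

\subsection*{Step 7 - Pass to a compact quotient and conclude}
By Proposition \ref{prop:sep}, for almost every $\lambda$ there exists $\rho>0$ such that $\lambda$ is $(N,\rho)$-separated for infinitely many $N$. Take such a $\lambda$, with $T$ ergodic and with an essential value $a\neq0$. Suppose that $T_f$ is not ergodic on $I\times G_f$.

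By (E1), a non-constant bounded invariant function descends to $I\times(G_f/a\Z)$. Expand it in a Fourier series on the compact group $G_f/a\Z$. Since $T$ is ergodic, we get a non-trivial character $\xi$ of $G_f$ and a measurable function $\psi$ with $|\psi|=1$ such that
\begin{equation}\label{eq:cob}
\xi(f(x))=\psi(x)/\psi(T(x))\qquad\text{for a.e. }x.
\end{equation}
We show that $\xi(\sigma_i)=1$ for every $i$, by a tower argument like the one behind Veech's criterion for eigenvalues \cite{Veech84}.

Let $N$ be a value for which $\lambda$ is separated, and put $J=[\beta_i-\frac{\rho}{2N},\beta_i+\frac{\rho}{2N}]$. The intervals $T^j(J)$, $|j|\leq N$, are pairwise disjoint, since otherwise $\beta_i\in T^j(J_i)$ for some $0<j\leq2N$. Write
\[\osc(\psi,Y)=|Y|^{-2}\iint_{Y\times Y}|\psi(x)-\psi(x')|\,dx\,dx'.\]
By \eqref{eq:cob} and separation, $\osc(\psi,T^j(J))$ takes the same value for all $1\leq j\leq N$. Averaging over these $j$, we obtain for any continuous $\phi$ on $[0,1]$
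\[\osc(\psi,T(J))\leq\max_{1\leq j\leq N}\osc(\phi,T^j(J))+\frac2\rho\|\psi-\phi\|_{L^1}.\]
Hence $\osc(\psi,T(J))\to0$ as $N\to\infty$ through separated values. The same argument with $-N<j\leq0$ gives $\osc(\psi,J)\to0$. By \eqref{eq:cob},
\[\tfrac12|\xi(\sigma_i)-1|=\osc(\xi\circ f,J)\leq\osc(\psi,J)+\osc(\psi,T(J))\longrightarrow0.\]

It follows that $\xi\circ f$ is a constant $\zeta$, and $\overline\zeta$ is an eigenvalue of $T$. We have $\zeta\neq1$, because the values of $f$ generate a dense subgroup of $G_f$. As $\xi$ is a character of the compact group $G_f/\sigma_1\Z$, the number $\zeta$ belongs to a countable set that depends only on $f$.

It remains to note that a given number other than $1$ is an eigenvalue of $T_\lambda$ only for a null set of $\lambda$. If $\pi$ is not a rotation permutation, then almost every $T_\lambda$ is weakly mixing, by the theorem of Avila and Forni \cite{AF}. Otherwise, $T_\lambda$ is a circle rotation whose angle is a non-constant affine function of $\lambda$, and only countably many angles give the prescribed eigenvalue. This proves Theorem \ref{thm:main}.\qed

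\section{Proof of Theorem \ref{thm:base}}\label{sc:base}

Suppose the theorem fails. Then there are $0<\theta_0<1$ and a set $W\subseteq(0,1)$ of positive measure such that, for $\beta\in W$, the group $E(f_\beta)$ is discrete and $\|S_nf_\beta\|_{L^1}\leq n^{\theta_0}$ for infinitely many $n$. Fix $\theta$ with $(1+\theta_0)/2<\theta<1$, take $\eta$ from Theorem \ref{thm:returns}, and put $c=\eta/4$. After shrinking $W$, there is $0<a\leq|\sigma|c/3$ such that $U=U(a,3a)$ is disjoint from $E(f_\beta)$ for all $\beta\in W$.

Let $K\subseteq(0,1)\times I$ be given by Lemma \ref{lem:selection}. By the Lebesgue density theorem and Fubini's theorem, we can fix $\beta\in W$ with $|K_\beta|>0$ such that, for almost every $x\in K_\beta$, the point $\beta$ is a density point of $\{\beta':(\beta',x)\in K\}$.

\subsection*{Step 1 - Bound the Birkhoff sums}
Let $n$ satisfy $\|S_nf_\beta\|_{L^1}\leq n^{\theta_0}$, and choose $k$ with $n^2\leq2^k<2n^2$. Then
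\[\max_{j<2^k}|S_jf_\beta|\leq\sum_{i<2n}|S_nf_\beta|\circ T^{in}+n\sup|f_\beta|.\]
The right-hand side has $L^1$-norm $O(n^{1+\theta_0})=o(2^{\theta k})$. So hypothesis (i) of Theorem \ref{thm:returns} holds along these values of $k$.

\subsection*{Step 2 - Discard the bad points}
Define
\begin{align*}
B_l'&=\bigcup_{0\leq j<2N}T^{-j}\big([\beta,\beta+c/N)\big),\\
B_l''&=\Big\{x:\big|\{s\in[0,c/N]:(\beta+s,x)\notin K\}\big|>\tfrac{a}{6|\sigma|N}\Big\},
\end{align*}
and $B_l=K_\beta\cap(B_l'\cup B_l'')$. The choice of $\beta$ gives $|K_\beta\cap B_l''|\to0$. Moreover, $|B_l'|\leq2c$ and $|B_l'\triangle T^{-1}(B_l')|\leq2c/N$. So for every fixed $p\geq1$,
\[|K_\beta\cap B_l'|=\int_{B_l'}\frac1pS_p\chi_{K_\beta}+o(1)\leq2c|K_\beta|+\Big\|\frac1pS_p\chi_{K_\beta}-|K_\beta|\Big\|_{L^1}+o(1).\]
By the mean ergodic theorem, $\limsup_l|B_l|\leq2c|K_\beta|=\frac\eta2|K_\beta|$. Thus hypothesis (ii) holds for all large $k$.

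\subsection*{Step 3 - Move the discontinuity}
Theorem \ref{thm:returns} gives $l$, $n\in[N,2N)$ and $x$ with $x,T^n(x)\in K_\beta\setminus B_l$ and $|S_nf_\beta(x)|<a/2$. Since $x\notin B_l'$,
\[S_nf_{\beta+s}(x)=S_nf_\beta(x)+\sigma ns\qquad\text{for }0\leq s\leq c/N,\ \beta+s<1.\]
This number lies in $U$ when $3a/2\leq|\sigma|ns\leq5a/2$. These values of $s$ form a subinterval of $[0,c/N]$ of length greater than $a/(2|\sigma|N)$. As neither $x$ nor $T^n(x)$ belongs to $B_l''$, one of them satisfies $x,T^n(x)\in K_{\beta+s}$. This contradicts \eqref{eq:avoid}.\qed

\section{Proof of Theorem \ref{thm:returns} and of the auxiliary propositions}\label{sc:aux}

\subsection{Returns at prescribed scales}
The \emph{scale} of an integer $n\geq1$ is $\lfloor\log_2n\rfloor$.

\begin{lemma}\label{lem:count}
A set of integers whose positive differences have at most $p$ distinct scales has at most $2^p$ elements.
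\end{lemma}

\begin{proof}
This is clear for $p=0$. If $l$ is the largest scale that occurs, the set lies in two consecutive blocks of $2^l$ integers. The scale $l$ does not occur within either block, so the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:returns}]
Let $H(t)=-t\log_2t-(1-t)\log_2(1-t)$. Choose $0<\eta<1/4$ with $H(2\eta)+2\eta<1-\theta$, and let $k$ be a large term of the given sequence.

For $z\in K$ put $\mathcal L(z)=\{l<k:z\in B_l\}$. By (ii) and Markov's inequality, the set $K'=\{z\in K:\#\mathcal L(z)\leq2\eta k\}$ has measure at least $|K|/2$. The function $2^{-k}S_{2^k}\chi_{K'}$ is bounded by $1$ and has mean at least $|K|/2$. So it is at least $|K|/4$ on a set of measure at least $|K|/4$. By (i), this set contains a point $z$ with $|S_jf(z)|\leq2^{\theta k}$ for all $j<2^k$.

Consider the times $0\leq j<2^k$ with $T^j(z)\in K'$. There are at least $2^k|K|/4$ of them. Classify them according to the integer $\lfloor S_jf(z)/\epsilon\rfloor$ and the set $\mathcal L(T^j(z))$. The number of classes is at most
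\[\big(2^{\theta k+1}/\epsilon+2\big)\,2^{H(2\eta)k}.\]
For large $k$, some class therefore has more than $2^{2\eta k}$ elements. By Lemma \ref{lem:count}, it contains two times $j<j'$ such that the scale $l$ of $j'-j$ does not belong to $\mathcal L(T^j(z))=\mathcal L(T^{j'}(z))$. Take $x=T^j(z)$ and $n=j'-j$.
\end{proof}

\subsection{Balanced scales and deviations}
Let $\|A\|$ be the sum of the entries of a non-negative matrix $A$. Zorich \cite{Zorich96} proved that his acceleration of the Rauzy--Veech renormalization preserves an ergodic probability measure on each Rauzy class, equivalent to the Lebesgue measure, and that the logarithm of the norm of its matrix cocycle is integrable.

The Rauzy--Veech matrices of almost every IET eventually become positive \cite[Corollary 5.3]{Viana}. So there are $p\geq1$ and a set $\mathcal Y$ of positive measure on which the product of the first $p$ Zorich matrices is positive. For almost every $\lambda$, let $r_0<r_1<\dots$ be the Rauzy--Veech times of every $p$-th visit to $\mathcal Y$. The matrix $A_j$ of the path from $r_j$ to $r_{j+1}$ is then positive. Put $g_j=\log_2\|A_j\|\geq2$.

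By Kac's formula, the function $\tilde g=\log_2\|\cdot\|$ of the first return cocycle is integrable on $\mathcal Y$. Each $g_j$ is at most a sum of $p$ consecutive values of $\tilde g$. Birkhoff's theorem for the first return map gives, for almost every $\lambda$ and all integers $L\geq0$,
\begin{equation}\label{eq:tail}
\limsup_{k\to\infty}\frac1k\sum_{j<k,\ g_j>L}g_j\leq\omega(L):=p^2\int_{\{\tilde g>L/p\}}\tilde g,
\end{equation}
where the measure on $\mathcal Y$ is normalized. Here $\omega(0)<\infty$, and $\omega(L)\to0$ as $L\to\infty$.

Let $q^j$ and $y^j$ be the heights and lengths at time $r_j$, and put $h_j=\max_\alpha q^j_\alpha$. The positivity of $A_j$ and the identity $\langle q^{j+1},y^{j+1}\rangle=1$ give
\begin{equation}\label{eq:pos}
\min_\alpha q_\alpha^{j+1}\geq|q^j|_1\geq h_j,\qquad\min_\alpha y_\alpha^j\geq|y^{j+1}|_1\geq\frac1{h_{j+1}},\qquad2^j\leq h_j,\qquad h_{j+1}\leq2^{g_j}h_j.
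\end{equation}
Positivity also means that a passage through a tower of time $r_{j+1}$ contains a passage through every tower of time $r_j$.

\begin{proof}[Proof of Proposition \ref{prop:bal}]
Choose $L$ with $6\omega(L)\leq\epsilon$, and put $R=2^{2L+1}$. For large $l$, define $j$ by $h_j<N/R\leq h_{j+1}$. The towers of scale $l$ occur at a time in $(r_j,r_{j+1}]$.

Suppose that $g_{j-1},g_j,g_{j+1}\leq L$. By (T3) and \eqref{eq:pos}, these towers satisfy
\[q_\alpha\geq h_{j-1}\geq2^{-2L}h_{j+1}\geq N/R^2,\qquad y_\alpha\geq1/h_{j+2}\geq2^{-2L}/h_j\geq1/N.\]
Also $2h_{j+2}\leq Rh_j<N$. So an orbit segment of length $N$ contains a full passage through a tower of time $r_{j+2}$. It then visits every floor of time $r_{j+1}$, and hence every floor of scale $l$. Thus $l$ is balanced.

Each $j$ arises from at most $1+g_j\leq2\max\{g_{j-1},g_j,g_{j+1}\}$ scales $l$, and $j<l$ by \eqref{eq:pos}. So the number of unbalanced scales below $k$ is at most
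\[O(1)+6\sum_{j\leq k,\ g_j>L}g_j.\]
The proposition follows from \eqref{eq:tail}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dev}]
For $x$ in the base of a tower of time $r_j$, let $a_j(x)$ be the average of $f$ along the passage of $x$ through that tower. Put $o_j=\sup a_j-\inf a_j$. Since $f$ has zero mean, $|a_j|\leq o_j$.

Each value of $a_{j+1}$ is a convex combination of values of $a_j$. In this combination, a point in the base of a fixed tower of height $h_j$ has weight at least $h_j/h_{j+1}\geq2^{-g_j}$. On that base $a_j$ oscillates by at most $\Var(f)/h_j$, because the floors are disjoint intervals. Hence
\[o_{j+1}\leq(1-2^{-g_j})\,o_j+2^{-j}\Var(f).\]
Put $C=\omega(0)+1$. For large $k$ we have $\sum_{j<k}g_j\leq Ck$. So at least $k/4-1$ indices $j\in[k/2,k)$ satisfy $g_j\leq4C$. It follows that $o_k=O(2^{-bk})$, where $b>0$ depends only on $C$. Also $h_k=O(2^{Ck})$.

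An orbit segment consists of full passages through towers of time $r_k$ and at most $2h_k$ further points. Thus $|S_nf|\leq no_k+2h_k\sup|f|$. Taking $k=\lfloor(\log_2n)/(2C)\rfloor$ gives $\sup|S_nf|=O(n^{1-b/(2C)}+n^{1/2})$.
\end{proof}

\subsection{Separation}
We view a line of IETs as the family of directional flows on one translation surface, as in \cite{MW}. We use Masur's theorem \cite{Masur90}: on a compact translation surface with a finite set $\Sigma$ of marked points containing all the cone points, the number of saddle connections of length at most $L$ is $O(L^2)$. Regular points are allowed in $\Sigma$, since they become cone points on a suitable branched double cover.

\begin{proof}[Proof of Proposition \ref{prop:sep}]
We use the suspension of \cite{Masur82}. Put $\tau_\alpha=\pi_1(\alpha)-\pi_0(\alpha)$, so that $\sum_\alpha\tau_\alpha=0$. Concatenating the vectors $(\lambda_\alpha,\tau_\alpha)$ in the orders $\pi_0$ and $\pi_1$ gives two broken lines from $(0,0)$ to $(1,0)$. By irreducibility, apart from these endpoints, the first lies above the horizontal axis and the second below it. Gluing equally labelled sides of the polygon that they bound gives a translation surface $X_\lambda$.

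The vertical flow on $X_\lambda$ has $T_\lambda$ as its first return map to $I\times\{0\}$. The return times are bounded by a constant $h\geq1$ that depends only on $\pi$. Let $\Sigma$ consist of the vertices of the polygon and the points $(\beta_i,0)$. As $\tau$ is an integer vector, the vertical component of every saddle connection is an integer.

Fix $\lambda$, and let $\lambda+s\tau\in\Lambda$; then $|s|<1$. The shear $(a,b)\mapsto(a+sb,b)$ maps $X_\lambda$ to $X_{\lambda+s\tau}$ and fixes $I\times\{0\}$ pointwise, so it preserves $\Sigma$. Let $\rho\leq1$ be so small that the intervals $[\beta_i-\rho,\beta_i+\rho]$ are disjoint and contained in $(0,1)$.

Suppose that $\lambda+s\tau$ is not $(N,\rho)$-separated. Then some $J_i$, flowed upwards or downwards on $X_{\lambda+s\tau}$, meets $\Sigma$ at a nonzero time of absolute value at most $3hN$. Up to the first such time it sweeps out an immersed rectangle. This rectangle contains a saddle connection from $(\beta_i,0)$ to the point that is met. Hence $X_\lambda$ has a saddle connection with holonomy $(a,b)$ such that
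\begin{equation}\label{eq:sc}
1\leq|b|\leq3hN,\qquad|a+sb|\leq\rho/N.
\end{equation}
Its length is at most $3|b|$. By Masur's theorem, at most $C_\lambda4^p$ of these saddle connections have $2^p\leq|b|<2^{p+1}$. Each of them satisfies \eqref{eq:sc} for a set of $s$ of measure at most $2\rho/(2^pN)$. Summing over $2^p\leq3hN$, we find that the non-separated values of $s$ have measure at most $12hC_\lambda\rho$, for every $N$.

So on each line parallel to $\tau$, the supremum over $N$ of the measure of the non-separated parameters tends to $0$ with $\rho$. This supremum is at most $2$. Fubini's theorem and dominated convergence finish the proof.
\end{proof}

\appendix
\section{Measurable selection}\label{appendix}

\begin{proof}[Proof of Lemma \ref{lem:selection}]
Let $\mathfrak M$ be the Polish space of measurable subsets of $I$ modulo null sets, viewed as a closed subset of $L^1(I)$. For $n\geq1$, the function
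\[\Gamma_n(z,Y)=\int_I\chi_Y(x)\,\chi_Y(T_z^n(x))\,\chi_U(S_nf_z(x))\,dx\]
is Borel in $z$ and Lipschitz in $Y$, so it is Borel on $Z\times\mathfrak M$. Hence the set of pairs $(z,Y)$ with $|Y|>0$ and $\Gamma_n(z,Y)=0$ for all $n$ is Borel. Its projection $Z_U$ is analytic, and thus Lebesgue measurable. By the Jankov--von Neumann theorem \cite[Theorem 18.1]{Kechris}, there is a Lebesgue measurable map $z\mapsto Y_z$ on $Z_U$ such that $Y_z$ avoids $U$.

A measurable map into $L^1(I)$ has a jointly measurable version. So there is a Borel set $K'\subseteq Z\times I$ whose fibre agrees with $Y_z$ modulo null sets for almost every $z\in Z_U$, and is empty for all other $z$. The pairs $(z,x)\in K'$ such that $T_z^n(x)\in K'_z$ and $S_nf_z(x)\in U$ for some $n\geq1$ form a Borel set with null fibres. Removing it from $K'$ gives the required set $K$.
\end{proof}

\end{document}
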